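\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\spec{\operatorname{spec}}
\def\fr{f^{\mathrm r}}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\fh{\mathfrak h}
\def\eps{\varepsilon}
\def\dG{\mathrm{d\Gamma}}
\def\one{\mathbf 1}

\begin{document}
\title{The dilute Fermi gas with many spin states:\\ from Huang--Yang to Lee--Huang--Yang}
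\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a three-dimensional dilute gas of fermions with $q$ spin states and a repulsive interaction of finite range, possibly with a hard core. We determine the first correction to the mean-field energy in the thermodynamic limit, with a relative error that vanishes at low density uniformly in $q$. The correction is the sum of all particle-hole ring diagrams, as predicted for large $q$ by Furnstahl and Hammer. If $\rho$ is the density and $a$ the scattering length, it reduces to the Huang--Yang term for $q\ll(\rho a^3)^{-1/2}$, and to the Lee--Huang--Yang term of the Bose gas for $q\gg(\rho a^3)^{-1/2}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is a gas of fermions with $q$ spin states and a repulsive, spin-independent interaction of scattering length $a$. Let $e(\rho,q)$ be its ground state energy per unit volume at density $\rho$, in units with $\hbar=2m=1$, and let $k_F=(6\pi^2\rho/q)^{1/3}$ be the Fermi momentum. For fixed $q$ and $\rho a^3\to0$, Huang, Lee and Yang \cite{HY,LeeY} predicted that
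\begin{equation}\label{eq:HY}
e(\rho,q)=\frac35k_F^2\rho+\Big(1-\frac1q\Big)4\pi a\rho^2\Big(1+\frac{6(11-2\ln2)}{35\pi}k_Fa+\dots\Big).
\end{equation}
The first two terms were established by Lieb, Seiringer and Solovej \cite{LSS}. Another proof for $q=2$, which treats particle-hole pairs as bosons, was given in \cite{FGHP}. The third term was proved by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS}, for $q=2$ and square integrable potentials; see \cite{CWZ} for positive temperature.

For spinless bosons, the corresponding expansion is the Lee--Huang--Yang formula \cite{LHY},
\begin{equation}\label{eq:LHY}
e_{\rm B}(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+\dots\Big).
\end{equation}
The proof of the leading term was completed by Lieb and Yngvason \cite{LY}. The second term is due to Yau and Yin \cite{YY} as an upper bound, and to Fournais and Solovej \cite{FS} as a lower bound. The upper bound for hard cores was obtained recently in \cite{BBCOS}.

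The Pauli principle weakens as $q$ grows, so the Fermi gas should turn into a Bose gas for $q\to\infty$ \cite{JW}. The onset of this effect has been observed in $SU(q)$-symmetric atomic gases \cite{Song}. However, the correction in (\ref{eq:HY}) vanishes in this limit, instead of approaching the one in (\ref{eq:LHY}). The reason is that the expansion parameter behind (\ref{eq:HY}) is $qk_Fa$. When it is of order one, all orders of perturbation theory contribute, however dilute the gas is. By a formal $1/q$ expansion, Furnstahl and Hammer \cite{FH} predicted in 2002 that the correction is then the sum of the particle-hole ring diagrams. As far as we know, there has been no rigorous derivation.

We prove this prediction in a form that is uniform in $q\geq2$. A single formula thus contains (\ref{eq:HY}), the correction in (\ref{eq:LHY}), and the whole crossover between them. Ring sums have been justified before for mean-field fermions in a fixed volume \cite{BNPSS,CHN}, and as an upper bound for a dense gas in the thermodynamic limit \cite{BLPS}. Here we need both bounds in infinite volume, together with the short-range correlations that produce the scattering length. A further difficulty is that, for large $q$, the Pauli principle gives no useful bound on the local density.

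Two steps of the proof use the fact that removing particles cannot lower the energy of a grand canonical ground state. Removing close pairs, we reduce the upper bound to a soft potential. This step is usually done with a Jastrow factor \cite{BBCOS,HSS}; that soft potentials need only simple trial states is known from \cite{ESY}. Removing particles from crowded regions, we get pointwise bounds on the correlation functions, by an argument related to the Schr\"odinger inequalities of \cite{HO}. These bounds replace the localization to boxes.

Our trial state is an almost-bosonic Bogoliubov transformation of the Fermi sea. Its form, the smoothing of the Fermi ball and the use of Gr\"onwall's lemma along an interpolation are taken from \cite{FGHP}. In our case the kernel is not small, and the transformation has to be followed to all orders. In the lower bound we complete squares, as in \cite{FS,Br,CHN,GHNS}, and we use an uncertainty inequality of the type found by Pitaevskii and Stringari \cite{PS}.

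Section \ref{sec:res} contains the main result, and Section \ref{sec:fock} the two removal arguments. The trial state is defined in Section \ref{sec:T} and studied in Section \ref{sec:prop}. The lower and upper bounds are proved in Sections \ref{sec:low} and \ref{sec:up}. The appendices collect facts about the ring sum and the cutoff functions.

\section{Main result}\label{sec:res}

Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and supported in $|x|\le R_0$. Its scattering length is given by
\begin{equation}\label{eq:a}
8\pi a=\min_{\varphi\in\dot H^1(\mathbb R^3)}\int\big(2|\nabla\varphi|^2+V(1-\varphi)^2\big),
\end{equation}
and we call the minimizer $\varphi_V$. On the torus $\mathbb T_L$ of side $L$, with $V$ periodized, consider
\[
H_N=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}V(x_i-x_j)
\]
as a quadratic form on $\bigwedge^NL^2(\mathbb T_L;\mathbb C^q)$. Let $E_L(N)$ be its ground state energy, and let $e(\rho,q)=\lim E_L(N)/L^3$ as $L\to\infty$, $N/L^3\to\rho$. By the standard theory \cite{R}, the limit exists, it is convex in $\rho$, and
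\begin{equation}\label{eq:ens}
\lim_{L\to\infty}L^{-3}\min_N\big(E_L(N)-\mu N\big)=\inf_{\rho}\big(e(\rho,q)-\mu\rho\big).
\end{equation}

For $k\neq0$, we write $\av{\cdot}$ for the integral over $\{h:|h|\le k_F<|h+k|\}$, divided by the volume of the Fermi ball. For functions of $h$ and $h'$, both variables are integrated. With $\lambda=|h+k|^2-|h|^2$, we set
\begin{equation}\label{eq:Ek}
\Pi_k(\omega)=\Big\langle\!\!\Big\langle\frac{2\lambda}{\lambda^2+\omega^2}\Big\rangle\!\!\Big\rangle,\qquad
E_k(t)=\frac1{2\pi}\int_0^\infty\big[\ln(1+t\Pi_k(\omega))-t\Pi_k(\omega)\big]d\omega .
\end{equation}
The \emph{ring sum} is
\[
\cR(t,k_F)=\int_{\mathbb R^3}\frac{dk}{(2\pi)^3}\Big(E_k(t)+\frac{t^2}{4k^2}\Big).
\]
It is positive and of order $t^2(k_F+\sqrt t)$, see Lemma \ref{lem:ring}.

\begin{theorem}\label{thm:main}
Let $V$ be as above, with $a>0$. Then
\begin{equation}\label{eq:main}
e(\rho,q)=\frac35k_F^2\rho+\Big(1-\frac1q\Big)\Big[4\pi a\rho^2+\big(1+r(\rho,q)\big)\,\cR(8\pi a\rho,k_F)\Big],
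\qquad \lim_{\rho\to0}\,\sup_{q\ge2}|r(\rho,q)|=0 .
\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] For $t=8\pi a\rho$, the ratio $t/k_F^2=4qk_Fa/(3\pi)$ is a constant times $(q^2\rho a^3)^{1/3}$. Keeping it fixed, we obtain the prediction of \cite{FH}.
\item[(ii)] By Lemma \ref{lem:ring}, the third term in (\ref{eq:HY}) is asymptotically correct if and only if $q^2\rho a^3\to0$. If instead $q^2\rho a^3\to\infty$, then $e(\rho,q)-\frac35k_F^2\rho$ has the expansion (\ref{eq:LHY}).
\item[(iii)] For fixed $q$, the theorem extends the equal-density case of \cite{GHNS} to every spin and to hard cores. Unlike \cite{GHNS}, it gives no rate of convergence.
\end{itemize}
\end{remark}

\section{Second quantization and a priori estimates}\label{sec:fock}

\subsection{Units and notations}

Let $t=8\pi a\rho$ and $\theta=1-1/q$. It suffices to prove $r\to0$ along a subsequence of an arbitrary sequence $(\rho,q)$ with $\rho\to0$. The statement is scale invariant. For each element of the sequence, we choose the unit of length so that $\max\{t,k_F\}=1$. In these units,
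\begin{equation}\label{eq:units}
a\to0,\qquad R_0\le Ca,\qquad C^{-1}\le\rho\le q,\qquad t/\rho=8\pi a .
\end{equation}
We may assume that $t\to t_0$, $k_F\to k_0$, and that $\rho$ is bounded or tends to infinity. We have to compute $e$ up to $o(t^2)$.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item The limit $L\to\infty$ is taken first, and errors that vanish with it are omitted. We write $\int_k$ for $L^{-3}\sum_{k\in\frac{2\pi}L\mathbb Z^3}$ and for its limit $\int dk/(2\pi)^3$. Functions on $\mathbb R^3$ are periodized when needed.
\item $\mathcal B_F$ is the set of lattice momenta with $|h|\le k_F$. We take $N=q|\mathcal B_F|$ and identify $\rho$ with $N/L^3$. The filled Fermi sea is $\Omega$.
\item Constants $c,C$ depend only on $V$ and on their subscripts. The constants in $\lesssim$ and $O(\cdot)$ may also depend on cutoffs and test functions that are fixed along the sequence. The symbol $o(1)$ refers to the sequence.
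\item $\chi$ is smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For a large cutoff $\Lambda$, we set $w(k)=\chi(|k|/\Lambda)^2$ and $m=1-w$.
\item $a_{x\sigma}=L^{-3/2}\sum_pe^{ip\cdot x}\hat a_{p\sigma}$ are the annihilation operators on Fock space, $\dG$ is second quantization, $\cN$ is the number operator and $\cH_V=\bigoplus_NH_N$.
\item Omitted spin indices are summed in norms, as in $\|a_ya_x\psi\|^2=\sum_{\sigma\sigma'}\|a_{y\sigma'}a_{x\sigma}\psi\|^2$. Mixed states are represented by vectors $\psi$ in an enlarged space, and $\langle A\rangle=\langle\psi,A\psi\rangle$.
\end{itemize}

\subsection{Comparison with a soft potential}

Let $\ell=a^{7/10}$, and let $W$ be the multiple of $\one(|x|\le\ell)$ with scattering length $a$. The explicit solution of the scattering equation gives $\int W=8\pi a(1+o(1))$ and $0\le\varphi_W\le Ca/(|x|+\ell)$. Let $\mathcal C=\sum_{i\ne j}\one(|x_i-x_j|\le\ell)$.

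\begin{lemma}[Removal of close pairs]\label{lem:soft}
For all $\mu\ge0$,
\[
\inf\spec(\cH_V-\mu\cN)\le\inf\spec(\cH_W-\mu\cN+\mu\,\mathcal C).
\]
\end{lemma}
\begin{proof}
Suppose first that $V$ is bounded, and set $F_0=1-\varphi_W$, $F_1=1-\varphi_V$. Both are positive, and they agree for $r=|x|\ge\ell$. We have $F_1\le F_0$. Indeed, $rF_0$ is convex in $r$, so $rF_0\geq r-a=rF_1$ for $r\ge R_0$. For $r\le R_0$, we have $F_1\le1-a/R_0\le1-Ca/\ell\le F_0$. Define
\[
F_s=(1-s)F_0+sF_1,\qquad W_s=2\Delta F_s/F_s,\qquad \zeta=-2\partial_sF_s/F_s .
\]
Then $W_0=W$ and $W_1=V$. The functions $W_s$, $\zeta$ are nonnegative and supported in $r\le\ell$, and $\partial_sW_s=-F_s^{-2}\operatorname{div}(F_s^2\nabla\zeta)$.

Let $\cE(s)=\inf\spec(\cH_{W_s}-\mu\cN+\mu\,\mathcal C)$. Only finitely many particle numbers compete, so $\cE$ is continuous and attained. Let $\psi$ be a ground state with at least two particles, and test its eigenvalue equation with $\zeta(x_1-x_2)\psi$. For fixed $x_1,x_2$, the remaining particles contribute at least $\cE(s)$. Their interaction with the first two is nonnegative. On the support of $\zeta$, the pair $\{1,2\}$ contributes $2\mu$ to $\mu\,\mathcal C$, which cancels the term $-2\mu$. Hence
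\begin{align*}
0&\ge\Re\langle\zeta\psi,(-\Delta_1-\Delta_2+W_s(x_1-x_2))\psi\rangle\\
&=\sum_{i=1,2}\int\zeta F_s^2\,|\nabla_i(\psi/F_s)|^2+\langle\psi,\partial_sW_s(x_1-x_2)\psi\rangle .
\end{align*}
Thus $\langle\psi,\partial_s\cH_{W_s}\psi\rangle\le0$, which is trivial for fewer than two particles. By the variational principle, the upper right derivative of $\cE$ is nonpositive. Therefore $\cE(1)\le\cE(0)$, and the claim follows.

For general $V$, apply this to $\min\{V,n\}$. Its scattering length increases to $a$, so its soft potential is at most $W$. The ground state energies converge as $n\to\infty$, by monotone convergence and compactness.
\end{proof}

\begin{corollary}\label{cor:mu}
If $\mu\geq0$ and $L^{-3}\inf\spec(\cH_V-\mu\cN)\ge-\mu\rho$, then $\mu\le C$.
\end{corollary}
\begin{proof}
Use the Fermi sea of density $2\rho$ in Lemma \ref{lem:soft}. This gives $-\mu\rho\le C\rho-2\mu\rho+C\mu\rho^2\ell^3$, and $\rho\ell^3\to0$.
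\end{proof}

\subsection{Bounds on the local density}

\begin{proposition}\label{prp:dens}
Let $V$ be bounded, let $0\le\mu\le C$, and let $\psi$ be a mixture of ground states of $\cH_V-\mu\cN$ with definite particle numbers. Then
\begin{equation}\label{eq:rhon}
\rho_n(x_1,\dots,x_n):=\|a_{x_1}\cdots a_{x_n}\psi\|^2\le(C_0/a)^n\qquad\text{for }n\le a^{-1/2}.
\end{equation}
Moreover, let $\Psi=a(u_1)\cdots a(u_j)\psi$, with $j\le2$ and measures $u_i$ of total variation $O(1)$. If $u\ge0$ and $\|u\|_\infty\lesssim\|u\|_1\lesssim1$, then
\begin{equation}\label{eq:cond}
\int dy\,u(y)\|a_y\Psi\|^2\le Ca^{-1}\|u\|_1\|\Psi\|^2+O(a^{10}).
\end{equation}
The constants are the same for all truncations $\min\{V,n'\}$, $n'\geq 1$, of the original potential.
\end{proposition}
\begin{proof}
We use the bound of \cite{LY}: the Neumann energy of $n$ particles in a unit cube, with no symmetry imposed, is at least $4\pi an^2(1-CY^{1/17})$ if $Y=na^3$ is small and $a^{-1}\ge CY^{-6/17}$. We apply it to the first truncation of $V$, with $n$ a large multiple of $1/a$. By superadditivity in $n$, for any fixed $A$ and small $a$ this energy is at least $A(n-C_A/a)$ for all $n$. The same holds for cubes of side between $1$ and $2$.

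\step{Averaged bound.} We may assume that $\psi$ is pure. Let $\eta(x)=\exp(-\sqrt{1+x^2})$, so that $|\nabla\eta|+|\Delta\eta|\le C\eta$. Set $X=\sum_j\eta(x_j)$, $G=\exp\sqrt{1+X}$, and let $G_i$ be $G$ with particle $i$ left out. Then $G_i\le G\le CG_i$ and $\sum_j|\nabla_jG_i|^2\le CG_i^2$.

Test the eigenvalue equation with $\eta(x_i)G_i^2\psi$. For fixed $x_i$, the function $G_i\psi$ is antisymmetric in the other variables. The IMS formula and the variational principle for these variables give
\[
\int\eta(x_i)G_i^2\Big(|\nabla_i\psi|^2+\sum_{j\ne i}V(x_i-x_j)|\psi|^2\Big)\le C\int\eta(x_i)G_i^2|\psi|^2 .
\]
Summing over $i$, we find for $\Phi=G\psi$ that
\[
\sum_i\int\eta(x_i)\Big(|\nabla_i\Phi|^2+\sum_{j\ne i}V(x_i-x_j)|\Phi|^2\Big)\le C\int X|\Phi|^2 .
\]
Dividing the torus into cubes, the left side is at least $A\int(cX-C_A/a)|\Phi|^2$. For large $A$, we get $\int X|\Phi|^2\le(C/a)\|\Phi\|^2$. Half of the mass of $|\Phi|^2$ is therefore in $\{X\le2C/a\}$, and so $\|\Phi\|^2\le\exp(Ca^{-1/2})$. By Jensen's inequality, $\langle(aX)^n\rangle\le\langle e^{n\sqrt{aX}}\rangle\le C^n$ for $n\le a^{-1/2}$. The same is true for all translates of $\eta$.

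\step{Pointwise bound.} Fix $n$ variables in the eigenvalue equation and use the variational principle for the others. This gives $\Delta\rho_n\ge-2n\mu\rho_n$, hence $\rho_n\le e^{2n\mu}e^{\Delta}\rho_n$. The heat kernel is at most $C^n\prod_i\eta(x_i-y_i)$, and (\ref{eq:rhon}) follows from H\"older's inequality.

\step{Proof of (\ref{eq:cond}).} Let $Y=\sum_iu(x_i)$, $Y_0=4C_0\|u\|_1/a$ and $n=\lfloor a^{-1/4}\rfloor$. Let $Y_n$ be the part of $Y^n$ with distinct indices. Where $Y\ge Y_0$, we have $Y_n\ge(Y/2)^n$. Thus $Y\le Y_0+2^nY_0^{1-n}Y_n$. By (\ref{eq:rhon}), the expectation of the last term in $\Psi$ is $O(2^{-n}a^{-3})$.
\end{proof}

\section{The correlation structure}\label{sec:T}

\subsection{Heuristics}

If only a small fraction of the particles is excited, the operators $b_{k,h}=q^{-1/2}\sum_\sigma\hat a^*_{h\sigma}\hat a_{h+k,\sigma}$, with $|h|\le k_F<|h+k|$, are almost bosonic. Creating such a pair costs the kinetic energy $\lambda$. The density fluctuation is essentially linear in $b,b^*$, so the interaction is quadratic. In a bosonic quasi-free state given by symmetric operators $K_k$ in the variable $h$, the correlation energy of momentum $k$ is
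\begin{equation}\label{eq:G}
\mathcal G_k(K_k,t)=\tr\lambda\sinh^2K_k+\frac t2\langle1,(e^{2K_k}-1)1\rangle .
\end{equation}
Here the scalar product is the one given by $\av{\cdot}$. The infimum of (\ref{eq:G}) is $E_k(t)$. The counterterm $t^2/4k^2$ removes the part that is already contained in $4\pi a\rho^2$. For large $k$, the kernel should be given by the scattering solution.

\subsection{Definition of the correlation structure}

In Sections \ref{sec:T}, \ref{sec:prop} and \ref{sec:up}, $\varphi=\varphi_W$. We parametrize the Fermi ball by $\xi=h/k_F$. Fix a real function $A_k(\xi,\xi')$, smooth and compactly supported in
\begin{equation}\label{eq:O}
\mathcal O=\{(k,\xi,\xi'):\ |k|<2\Lambda,\ \ |\xi|,|\xi'|<1,\ \ |k+k_0\xi|,|k+k_0\xi'|>k_0\}.
\end{equation}
We require it to be symmetric in $\xi,\xi'$, and even in $(k,\xi,\xi')$. It will be chosen in Section \ref{sec:up}. Let
\[
\beta=a^{18/25},\qquad v(h)=\chi\Big(2+\frac{|h|/k_F-1}{\beta}\Big),
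\]
\[
K_k(h,h')=v(h)v(h')\big[tA_k(h/k_F,h'/k_F)-\rho\hat\varphi(k)m(k)\big].
\]
Far enough along the sequence, $K_k(h,h')=0$ unless $h+k$ and $h'+k$ are outside the Fermi ball.

\begin{definition}[The correlation structure]
For $s\in[0,1]$, let $\psi_s=e^{s(B^*-B)}\Omega$, where
\[
B^*=\frac1{2N}\sum_{k,h,h'}\sum_{\sigma\ne\sigma'}K_k(h,-h')\,\hat a^*_{h+k,\sigma}\hat a_{h\sigma}\,\hat a^*_{h'-k,\sigma'}\hat a_{h'\sigma'} .
\]
\end{definition}
These are translation invariant $N$-particle states. They are continuous and have finite energy, since $B^*$ comes from a two-body operator of finite rank with range in $H^2$.

We decompose $a_x=\sqrt\rho\,f_x+c_x$, where $f$ contains the momenta in $\mathcal B_F$ and $c$ the others. We set $\fr=v(-i\nabla)f$, and write $f^\sharp$ for either $f$ or $\fr$. Since $\|f^\sharp_{x\sigma}\|\le q^{-1/2}$, a factor $f^\sharp$ or $f^{\sharp*}$ can be dropped from a norm, whether its spin index is free or summed against another one. In position space,
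\begin{equation}\label{eq:Bx}
B^*=\frac12\int\pi(dz)\int dx_1dx_2\,\kappa_z(x_1-x_2)\sum_{\sigma_1\ne\sigma_2}c^*_{x_1\sigma_1}\fr_{x_1+z_1,\sigma_1}\,c^*_{x_2\sigma_2}\fr_{x_2+z_2,\sigma_2},
\end{equation}
where $\pi$ is a probability measure on $z=(z_1,z_2)$, and
\begin{equation}\label{eq:kappa}
|\kappa_z(x)|\le\kappa(x):=\frac{C_{A,\Lambda}\,t}{(|x|+\ell)(1+|x|)^4},\qquad\int\pi(dz)|\kappa_z(x)|\le\rho\varphi(x)+O(t).
\end{equation}
Indeed, $A$ has a Schwartz Fourier transform, and the term $\rho\hat\varphi m$ gives an atom of $\pi$ at $z=0$. The inverse Fourier transform of $\rho\hat\varphi m$ is $\rho\varphi+O(t)$. It is also the convolution of $\rho W(1-\varphi)$, of mass $t$, with the kernel of $m/2k^2$. That kernel decays rapidly and has an integrable gradient. Note that $\|\kappa\|_1+\|\kappa\|_2\lesssim t$ and $\|\kappa\|_\infty\lesssim t/\ell$.

By the support of $K$, the contraction of $c_x$ with $c^*_{x_i}$ in (\ref{eq:Bx}) can be taken to be $\delta(x-x_i)$. Also, $\{f^{\sharp*}_{y\sigma},\fr_{y'\sigma}\}=\rho^{-1}u(y'-y)$, where $\hat u=v$ or $v^2$, and
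\begin{equation}\label{eq:u}
\|u\|_\infty\le\rho/q,\qquad\|u\|_2^2\le\rho/q,\qquad\|u\|_1\le C/\beta .
\end{equation}
The last bound is obtained as in \cite{FGHP}: after scaling to $k_F=1$, radial integration by parts gives $|u(x)|\le C\min\{|x|^{-2},\beta^{-2}|x|^{-4}\}$.

\section{Bounds on interpolating states}\label{sec:prop}

All estimates in this section are uniform in $s$ and in the positions.

\subsection{Propagation of local moments}

Normal ordering shows that, for Fock space vectors $Z_\sigma(y)$,
\begin{equation}\label{eq:star}
\Big\|\sum_\sigma\int dy\,c^*_{y\sigma}Z_\sigma(y)\Big\|^2\le\int dy\,\|Z(y)\|^2+\int dydy'\,\|c_{y'}Z(y)\|\,\|c_yZ(y')\| .
\end{equation}
The same holds with all spin indices fixed to one value. Let $\Xi_n(x_1,\dots,x_n)$ be the sum of $\prod\kappa(x_i-x_j)$ over all collections of disjoint pairs $\{i,j\}$, the empty collection contributing $1$. For any function $g$,
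\begin{equation}\label{eq:Xi}
\int dy\,|g(y)|\,\Xi_{n+1}(x,y)\lesssim(\|g\|_1+\|g\|_2)\,\Xi_n(x).
\end{equation}

\begin{proposition}\label{prp:mom}
The following holds.
\begin{itemize}
\item[a)] $\|c_x\psi_s\|\lesssim t$, $\|f^{\sharp*}_y\psi_s\|\lesssim t\rho^{-1/2}$, and $\|c_{x_1}\cdots c_{x_n}\psi_s\|\lesssim\Xi_n$ for each fixed $n$.
\item[b)] $\|c_xc_y\psi_s\|\le\sqrt\theta\int\pi(dz)|\kappa_z(x-y)|+O(t^2)$. The part of $c_xc_y\psi_s$ with equal spins has norm $O(t^2)$.
\item[c)] $\|c_xf^{\sharp*}_y\psi_s\|=o(1)$ and $\|f^*_xf^*_y\psi_s\|^2=o(a)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $P$ be a nonempty product of $n$ operators $c_{x_i}$ and $j$ operators $f^{\sharp*}$. It annihilates $\Omega$ and commutes with $B$, so
\[
\|P\psi_s\|\le\int_0^sds'\,\|[P,B^*]\psi_{s'}\| .
\]
By Wick's theorem, $[P,B^*]$ is a sum over the nonempty sets of contractions between $P$ and (\ref{eq:Bx}), with the remaining operators of $B^*$ on the left.

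\step{Proof of a) and b).} Let $j=0$. One or both of the operators $c^*$ are contracted. Indicating omitted factors by subscripts, (\ref{eq:star}) gives
\begin{equation}\label{eq:gron}
\|[P,B^*]\psi_s\|\le\sum_{i<i'}\kappa(x_i-x_{i'})\|P_{ii'}\psi_s\|+\sum_i\Big(\|\kappa\|_2\|P_i\psi_s\|+\int dy\,\kappa(x_i-y)\|c_yP_i\psi_s\|\Big).
\end{equation}
Induction on $n$, (\ref{eq:Xi}) and Gr\"onwall's lemma for $\sup_x\|P\psi_s\|/\Xi_n$ give the bound by $\Xi_n$. For $n=1,2$ the argument also works with the weights $t$ and $\kappa+t^2$, since $\kappa*\kappa\lesssim t^2$. The densities of particles and holes agree, so $\rho\|f_y^*\psi_s\|^2=\|c_x\psi_s\|^2$. This proves a).

For $n=2$, the second sum in (\ref{eq:gron}) is now $O(t^2)$. The doubly contracted term has unequal spins, and $\sum_{\sigma\ne\sigma'}\|\fr_\sigma\|^2\|\fr_{\sigma'}\|^2\le\theta$. This proves b).

\step{Proof of c).} If $t_0=0$, it follows from a) and (\ref{eq:units}). Let $t_0>0$ and set $\delta=a/\beta$, so that $q^{-1/2}\le\rho^{-1/2}\lesssim\delta$ and $(\rho\beta)^{-1}\lesssim\delta$. We claim that $\|P\psi_s\|\lesssim\delta^j\Xi_n$, which suffices because $\delta^4=o(a)$. We use induction on $j$, and for each $j$ on $n$. The terms in which no $\fr$ is contracted are bounded by (\ref{eq:gron}). It remains to show that the others are $O(\delta^j\Xi_n)$.

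Contracting an operator $\fr_{\sigma_i}$ lowers $j$ by one, and replaces the operator by $\rho^{-1}u\,\delta_{\sigma_i\sigma}$. The $\ell^2$ norm of this factor in the spin indices is at most $q^{-1/2}$. If some $c^*$ is contracted too, the estimate leading to (\ref{eq:gron}) therefore gives the required bound.

If no $c^*$ is contracted, the term has the form, for fixed $z$ and with $\sigma$ free,
\[
Y_\sigma=\frac1\rho\int dx'\,u(x'+z_1-y)\,c^*_{x'\sigma}Z_\sigma(x'),\qquad
Z_\sigma(x')=\int dx''\kappa_z(x'-x'')\sum_{\sigma'\ne\sigma}c^*_{x''\sigma'}\fr_{x''+z_2,\sigma'}P'\psi_s .
\]
Here $P'$ is what remains of $P$, and the last $\fr$ may be contracted as well. Since $\sigma'\ne\sigma$, the operator $c_{y'\sigma}$ anticommutes with $c^*_{x''\sigma'}$. Thus (\ref{eq:star}), (\ref{eq:Xi}) and the induction hypothesis give
\[
\max_\sigma\|Z_\sigma(x')\|\lesssim\delta^{j-1}\Xi_n(x),\qquad\Big(\sum_\sigma\|c_{y'\sigma}Z_\sigma(x')\|^2\Big)^{1/2}\lesssim\delta^{j-1}\Xi_{n+1}(x,y').
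\]
Applying (\ref{eq:star}) for each $\sigma$, summing, and using (\ref{eq:u}), we find
\[
\|Y\|\lesssim\rho^{-1}(\sqrt q\,\|u\|_2+\|u\|_1)\,\delta^{j-1}\Xi_n\lesssim\delta^j\Xi_n .\qedhere
\]
\end{proof}

\subsection{Comparison with the bosonic flow}

Let $b(x,y)=\sum_\sigma f^{\sharp*}_{y\sigma}c_{x\sigma}$; we write $b^{\rm r}$ if $f^\sharp=\fr$. For two such operators $b=b(x,y)$ and $b'=b(x',y')$, define
\[
\alpha_s=\langle\psi_s,bb'\psi_s\rangle,\qquad\gamma_s=\langle\psi_s,b^*b'\psi_s\rangle .
\]
The operators $b$ are linear in the $b_{k,h}$. If the condition $\sigma\ne\sigma'$ is dropped, $B^*$ is quadratic in the $b^*_{k,h}$. Let $\alpha^{\rm B}_s,\gamma^{\rm B}_s$ be the functions obtained by dropping it, and replacing the $b_{k,h}$ by exact bosons. In momentum space, they are given by the matrices $\frac12\sinh(2sK_k)$ and $\sinh^2(sK_k)$.

\begin{proposition}\label{prp:bos}
We have $\alpha_s=\theta\alpha_s^{\rm B}+o(t)$ and $\gamma_s=\theta\gamma_s^{\rm B}+o(t)$. The part of $\alpha_s$ with equal spins is $o(t)$.
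\end{proposition}
\begin{proof}
The part with equal spins is $O(t^2q^{-1/2})=o(t)$, by Proposition \ref{prp:mom} b) and $t/q\le Ca$. Next,
\[
\partial_s\alpha=\big\langle[b,B^*]b'+[b',B^*]b+[b,[b',B^*]]\big\rangle,\qquad\partial_s\gamma=\big\langle b^*[b',B^*]+[b,B^*]^*b'\big\rangle .
\]
The commutators are computed from
\begin{equation}\label{eq:rules}
[b,c^*_{x_1\sigma}]=\delta(x-x_1)f^{\sharp*}_{y\sigma},\qquad[b,\fr_{y_1\sigma}]=-\rho^{-1}u(y_1-y)c_{x\sigma}.
\end{equation}

\step{Single commutators.} Let $D=(q/\rho)u$, so that $|D|\le1$. Then $[b,B^*]=\theta\,\mathcal T-\cE_1-\cE_2$, with
\begin{align*}
\mathcal T&=\int\pi(dz)\int dx_2\,\kappa_z(x-x_2)D(x+z_1-y)\,b^{\rm r}(x_2,x_2+z_2)^*,\\
\cE_1&=\int\pi(dz)\int dx_2\,\kappa_z(x-x_2)\sum_{\sigma\ne\sigma'}c^*_{x_2\sigma'}\fr_{x_2+z_2,\sigma'}\fr_{x+z_1,\sigma}f^{\sharp*}_{y\sigma},\\
\cE_2&=\rho^{-1}\sum_\sigma\int dy_1\,u(y_1-y)\,Z_\sigma(y_1)^*c_{x\sigma},\\
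Z_\sigma(y_1)^*&=\int\pi(dz)\int dx_2\,\kappa_z(y_1-z_1-x_2)\,c^*_{y_1-z_1,\sigma}\sum_{\sigma'\ne\sigma}c^*_{x_2\sigma'}\fr_{x_2+z_2,\sigma'} .
\end{align*}
By the Cauchy--Schwarz inequality, Proposition \ref{prp:mom} and (\ref{eq:Xi}),
\[
|\langle\cE_1b'\rangle|\lesssim t\sup\|cf^{\sharp*}\psi_s\|^2,\qquad|\langle b'^*\cE_1\rangle|\lesssim t^3\rho^{-1/2},\qquad|\langle b'^*\cE_2\rangle|\lesssim\frac{t^2}{\rho\beta}.
\]
For the fourth term we avoid $\|u\|_1$. Since $\psi_s$ is translation invariant and $|\hat u|\le1$, Plancherel's theorem gives $\|\int dy_1\,u(y_1-y)Z(y_1)\psi_s\|\le\|Z(0)\psi_s\|\lesssim t^2$. Therefore $|\langle\cE_2b'\rangle|\lesssim t^3/(\rho\ell)$. All four bounds are $o(t)$, by (\ref{eq:units}).

\step{Double commutator.} If the first rule in (\ref{eq:rules}) is used twice, we get a product of two operators $f^{\sharp*}\fr=D/q-\fr f^{\sharp*}$ with different spins. Its expectation is
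\[
\theta\alpha_*+O\Big(\frac t\ell\cdot\frac{t^2}\rho\Big),\qquad\alpha_*=\int\pi(dz)\,\kappa_z(x-x')D(x+z_1-y)D'(x'+z_2-y').
\]
If each rule is used once, the term contains one $c^*$, one $c$, a factor $|u|/\rho\le1/q$, and one integration against $\kappa$. It is $O(t^3/q)$. If the second rule is used twice, the term is $O(\rho^{-2}\|u\|_2\|u'\|_2\,t^3/\ell)$. These errors are again $o(t)$.

\step{Conclusion.} For exact bosons, the single and double commutators are $\mathcal T$ and $\alpha_*$. Thus $\partial_s(\alpha^{\rm B},\gamma^{\rm B})=(\alpha_*,0)+\mathcal L(\alpha^{\rm B},\gamma^{\rm B})$, with a linear map $\mathcal L$ of norm $O(\|\kappa\|_1)$ on bounded functions. We have shown that
\[
\partial_s(\alpha,\gamma)=\theta(\alpha_*,0)+\theta\mathcal L(\alpha,\gamma)+o(t).
\]
Since $|\alpha|\lesssim\kappa(x-x')+t^2$ and $|\gamma|\lesssim t^2$, we have $\mathcal L(\alpha,\gamma)=O(t^2)$. The second factor $\theta$ can thus be dropped at the cost $O(t^2/q)=o(t)$. Gr\"onwall's lemma gives the claim.
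\end{proof}

\section{Lower bound on the ground state energy}\label{sec:low}

Replacing the original potential by $\min\{V,n'\}$ lowers the energy, and changes $a$ arbitrarily little for large $n'$. Our constants do not depend on $n'$, so we may assume that $V$ is bounded.

Let $\mu\ge0$ be a slope at $N$ of the convex envelope of $E_L$. There is a mixture $\psi$ of ground states of $\cH_V-\mu\cN$ with $\langle\cN\rangle=N$ and $\langle\cH_V\rangle\le E_L(N)$. By averaging, we take it invariant under translations and spin rotations. By Corollary \ref{cor:mu}, Proposition \ref{prp:dens} applies. We define
\[
n(p)=\|\hat a_p\psi\|^2,\qquad S(k)=N^{-1}\big\|\big(\dG(e^{ik\cdot x})-N\delta_{k,0}\big)\psi\big\|^2 .
\]
For the Fermi sea, these are $n_0=q\one_{\mathcal B_F}$ and $S_0(k)=\av1$.

\subsection{Elimination of the high momenta}

Fix a large $M$, and then $\Lambda\geq M^4$. With $\Gamma=\Lambda^{7/8}$ and a sufficiently large constant $C_1$, let
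\[
\tau=m\,(p^2-\Gamma)+w\,\Gamma,\qquad\eps(p)=p^2-\tau(p)\big(1-\chi(4|p|/\Lambda)\big)-C_1\big(1-\chi(2|p|/M)\big).
\]
The function $\eps$ is smooth, it equals $p^2$ for $|p|\le M/2$, and it is at least $cM^2$ elsewhere. With $e_p=|\eps(p)-k_F^2|$, we set
\[
\fh=\int_p\eps\,(n-n_0)=\int_pe_p|n-n_0|,\qquad\cF=\fh+\frac t2\int_kw\,(S-S_0).
\]
Finally, let $l=\chi(|{-i\nabla}|/M)a$ and $\bar l=a-l$.

\begin{proposition}\label{prp:UV}
We have
\[
\frac{\langle\cH_V\rangle}{L^3}\ge\frac35k_F^2\rho+4\pi a\theta\rho^2+(1-o(1))\cF+(4\pi a)^2\|l_0l_0\psi\|^2\int_k\frac w{k^2}-C_M\Lambda^{-1/8}t^2-o(t^2).
\]
\end{proposition}
\begin{proof}
Let $g=V(1-\varphi_V)=-2\Delta\varphi_V$. We split $g=U+J$, with $\hat U=w\hat g$ and $\hat J=m\hat g$. Then $\|U\|_1+\|J\|_1\le Ca$. From (\ref{eq:cond}) and Jensen's inequality,
\begin{equation}\label{eq:ll}
\int dy\,|U(x-y)|\,\|a_y\bar l_x\psi\|^2+a\|l_y\bar l_x\psi\|^2+a^2\|l_zl_y\bar l_x\psi\|^2\le C\int_{|p|\ge M}n+O(a^{10}).
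\end{equation}

\step{First square.} Let $\Psi(x)=a_0a_x\psi$ and $Z(x)=l_0l_x\psi$. Expanding $V\|\Psi-(1-\varphi_V)Z\|^2\ge0$, we obtain
\begin{equation}\label{eq:sq}
V\|\Psi\|^2\ge U\|\Psi\|^2-U\|\Psi-Z\|^2-J\|Z\|^2+g\varphi_V\|Z\|^2+2J\Re\langle\Psi,Z\rangle .
\end{equation}
The interaction energy density is one half of the integral of the left side. Since $\Psi-Z=a_0\bar l_x\psi+\bar l_0l_x\psi$, the second term on the right is controlled by (\ref{eq:ll}). The third has integral zero, because $\|Z\|^2$ has Fourier support in $|k|\le4M$. Next, $\sup\|Z\|^2\le C_M\rho^2$: this follows from (\ref{eq:rhon}) if $t=1$, and from the boundedness of $l_{x\sigma}$ if $k_F=1$. By Bernstein's inequality, the fourth term integrates to $\|Z(0)\|^2\int g\varphi_V+O(a^3\rho^2)$, since $g\varphi_V$ is even and has range $O(a)$.

\step{Second square.} The last term in (\ref{eq:sq}) contributes $2\Re\langle a_x\psi,d_x\psi\rangle$, where
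\[
d_{x\sigma}=\frac12\int dy\,J(x-y)\sum_{\sigma'}a^*_{y\sigma'}l_{y\sigma'}l_{x\sigma}.
\]
As a function of $x$, this contains only momenta $|p|\ge\Lambda-2M$. If $G$ is the kernel of $1/\tau$, it follows that
\[
\int_{|p|\ge\Lambda/2}\tau n+2\Re\langle a_x\psi,d_x\psi\rangle\ge-\int dx'\,G(x-x')\langle d_x\psi,d_{x'}\psi\rangle .
\]
On the right side, we put $a_ya^*_{y'}$ in normal order. In the term with six operators, the support of $\hat J$ allows us to replace both operators $a$ by $\bar l$. This term is at most $\|G\|_1\|J\|_1^2\sup\|l\,l\,\bar l\psi\|^2$. It is controlled by (\ref{eq:ll}), since $\|G\|_1\le C$ by Lemma \ref{lem:cut}. The contracted term is
\[
-\frac14\sum_{h,h'}I(h,h')\langle Z_h,Z_{h'}\rangle,\qquad I(h,h')=\int_p\frac{\hat J(p-h)\hat J(p-h')}{\tau(p)},
\]
where $Z(x)=\sum_{|h|\le2M}e^{ih\cdot x}Z_h$. By Lemma \ref{lem:cut}, on this range $I-I(0,0)$ agrees with the Fourier transform of a function of $L^1$ norm at most $C_Ma^2(\Gamma^{-1}+o(1))$. So $I$ can be replaced by $I(0,0)$, at the cost $C_Mt^2(\Gamma^{-1}+o(1))$. The total coefficient of $\|Z(0)\|^2$ is then $\frac12\int g\varphi_V-\frac14I(0,0)$, which is evaluated in (\ref{eq:I00}).

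\step{Conclusion.} After subtracting the errors (\ref{eq:ll}), the remaining kinetic energy is at least $\int_p\eps n=\frac35k_F^2\rho+\fh$. The first term in (\ref{eq:sq}) gives $4\pi a\rho^2+\frac\rho2\int_k\hat U(S-1)$. We conclude using $S\ge0$, $\rho\hat U=tw(1-O(a^2))$, $a^2t=o(t^2)$ and $\int_kw(S_0-1)=-\rho/q$.
\end{proof}

\subsection{Extracting the ring sum}

Let $E^\eps_k$ be defined as in (\ref{eq:Ek}), with $\lambda=\eps(h+k)-h^2=e_{h+k}+e_h$. In this subsection $\lambda$ has this meaning.

\begin{proposition}\label{prp:IR}
If $\cF\lesssim t^2$, then $\|l_0l_0\psi\|^2\ge(\theta-o(1))\rho^2$, and
\begin{equation}\label{eq:IR}
\cF\ge\theta\int_kE_k^\eps(tw(k))-C\Lambda^{-1}t^2-o(t^2).
\end{equation}
\end{proposition}

\begin{proof}
The assumption gives $\fh+t\int_kwS\lesssim t$. If $k_0>0$, we also have
\begin{equation}\label{eq:Nex}
n_{\rm ex}:=\int_p|n-n_0|\lesssim qs+\fh/s\qquad\text{for all }0<s<1,
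\end{equation}
so that $n_{\rm ex}=o(\rho)$. Let $\hat c_p=\hat a_p$ for $p\notin\mathcal B_F$ and $\hat c_p=\hat a^*_p$ for $p\in\mathcal B_F$. The operator $\mathbb H_0=\sum_{p,\sigma}e_p\hat c^*_{p\sigma}\hat c_{p\sigma}$ has expectation $L^3\fh$.

Consider the first claim. If $\rho\to\infty$, it follows from $\|l_0l_0\psi\|^2\ge\|l_0\psi\|^4-C_M\rho$ and $\|l_0\psi\|^2\ge\rho-\fh$. If $\rho$ is bounded, then $k_F=1$, $q$ is bounded and $n_{\rm ex}\to0$. Normal ordering in the $\hat c$ shows that $\|l_0l_0\psi\|^2=\|l_0l_0\Omega\|^2+o(1)=\theta\rho^2+o(1)$.

To prove (\ref{eq:IR}), we distinguish three cases. In the last two, $\theta\to1$, and by Lemma \ref{lem:ring} the right side may be evaluated at $(t_0,k_0)$.

\medskip
\noindent{\bf Case 1: $t_0=0$.} Here $k_F=1$ and $\rho=q/6\pi^2$. Set $\mathfrak l=|\ln t|$.

\step{Reduction to the pair term.} Let $s_0\in[t^2,2t^2)$ be a power of two. Divide momentum space into the shell $||p|-1|\le s_0$, dyadic shells in $||p|-1|$ on both sides of it, and the region $|p|>2$. There are $O(\mathfrak l)$ shells. Write $p'\prec p$ if the shell of $p'$ lies strictly inside that of $p$. With $\hat u=\sqrt w$, let
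\[
\phi=\dG(u)-\rho,\qquad X=L^{-3}\sum_\sigma\sum_{p'\prec p}\hat u(p'-p)\,\hat a^*_{p'\sigma}\hat a_{p\sigma}.
\]
By translation invariance, $\langle[X,\phi]\rangle=\langle[X,X^*]\rangle=\int_pYn$, where
\[
Y(p)=\int_{p'}w(p-p')\big(\one(p\prec p')-\one(p'\prec p)\big).
\]
Hence $\|(\phi+X-X^*)\psi\|^2\ge0$ gives
\[
\rho\int_kwS=\langle\phi^2\rangle\ge\int_pYn+2\Re\langle X^2\rangle-2\|X\psi\|^2 .
\]
Comparison with the smooth radial function $\int_{p'}w(p-p')\operatorname{sgn}(|p'|-1)$ shows that $Y$ is constant up to $O(s_0+e_p)$. Since $\int_p(n-n_0)=0$, we get $\int_pYn=\rho\int_kwS_0+O(\fh+qs_0)$.

For a given pair of shells, the corresponding part of $X$ is an integral of $\sum_\sigma a^*_{x\sigma}a_{x\sigma}$ against $u(x)$, each operator being restricted to its shell. The operator of the shell farther from the Fermi surface, at distance of order $s'$, annihilates an excitation. The other has squared norm $O(s')$. Applied to $\psi$, this part thus has squared norm $O(qs'\cdot\fh/s')$. Therefore $\|X\psi\|\lesssim\mathfrak l^2\sqrt{q\fh}$.

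Let $s=\mathfrak l^{-6}$. Define $X_0$ by replacing $\one(p'\prec p)$ with $v_-(p')v_+(p)$. Here $v_\pm$ are smooth radial cutoffs, equal to $1$ on $\{|p|\le1-2s\}$ and $\{1+2s\le|p|\le3\Lambda\}$, and supported in $\{|p|\le1-s\}$ and $\{1+s\le|p|\le4\Lambda\}$, respectively. The bound on $\|X\psi\|$ also holds for $X_0$ and $X_1=X-X_0$. Moreover, by (\ref{eq:Nex}) and $\fh\lesssim t$,
\[
\|X_1^*\psi\|^2=\|X_1\psi\|^2+O(qs+n_{\rm ex})\lesssim qs .
\]
As $\langle[X_0,X_1]\rangle=0$, this gives $|\langle X^2-X_0^2\rangle|\lesssim q\,\mathfrak l^{-1}\sqrt\fh$. Altogether,
\begin{equation}\label{eq:pair}
\cF\ge(1-o(1))\fh+L^{-3}\langle\mathbb Q+\mathbb Q^*\rangle-o(t^2),
\end{equation}
where $\mathbb Q$ is the integral of $(t/2\rho)X_0^2$ over all translations.

\step{The pair term.} The operator $\mathbb Q^*$ is quartic in the $\hat c^*$. Dividing its kernel by the sum $\lambda+\lambda'$ of the four energies, we obtain $\mathbb B^*$ with $[\mathbb H_0,\mathbb B^*]=\mathbb Q^*$. Let $d_{p\sigma}=[\hat c_{p\sigma},\mathbb B^*]$. Then $\sum e_p\hat c^*_{p\sigma}d_{p\sigma}=\mathbb Q^*$, so for $0<\eta<1$,
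\[
\eta\mathbb H_0+\mathbb Q+\mathbb Q^*\ge-\eta^{-1}\sum_{p,\sigma}e_pd^*_{p\sigma}d_{p\sigma}.
\]
In position space, the last sum has the prefactor $(t/\rho)^2$, three spin sums, and a kernel of $L^1$ norm $O(s^{-C})$ per unit volume. Its six operators are bounded, and have momenta at distance at least $s$ from the Fermi surface. After normal ordering, each nonconstant term has a creation operator on the left and an annihilation operator on the right. By spin invariance, these give a factor $\fh/(qs)$. Such terms thus contribute $O(t^2s^{-C}\fh)=o(1)\fh$ per unit volume.

The constant term is $\langle\mathbb B^*\Omega,\mathbb Q^*\Omega\rangle$. Per unit volume, it equals
\[
\frac{t^2}2\int_k\Big\langle\!\!\Big\langle\frac{\zeta^2\,w(k)\big(w(k)-q^{-1}w(k')\big)}{\lambda+\lambda'}\Big\rangle\!\!\Big\rangle,\qquad k'=-k-h-h',
\]
where $\zeta$ is the product of the four cutoffs $v_\pm$. By the symmetry $k\leftrightarrow k'$, the numerator can be replaced by $\zeta^2[\theta w(k)^2+(w(k)-w(k'))^2/2q]$. The second part vanishes unless $|k|$ is of order $\Lambda$. There it is at most $C\Lambda^{-2}(w(k)+\Lambda^{-2})$, while $\lambda\ge c(\Lambda^2w(k)+1)$. So it contributes at most $Ct^2/\Lambda$. We insert this in (\ref{eq:pair}), use $\zeta\le1$ and (\ref{eq:second}), and let $\eta\to1$.

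\medskip
\noindent{\bf Case 2: $t_0>0$ and $k_0>0$.} Now $q$ and $\rho$ are comparable and tend to infinity. Choose finitely many even functions $0\le G_j(p,h)\le1$, smooth and with disjoint compact supports in $\{|p|>k_0>|h|\}$. Choose $\lambda_j>0$ with $\lambda\ge\lambda_j$ on the support of $G_j$. Let $\nu_j(k)$ be the limit of $\av{G_j(h+k,h)^2}$, a smooth function. For fixed $\delta>0$, set
\[
g_j(p,h)=\frac{G_j(p,h)}{\sqrt{\nu_j(p-h)+\delta}},\qquad b_{kj}=N^{-1/2}\sum_{h,\sigma}g_j(h+k,h)\,\hat c_{h\sigma}\hat c_{h+k,\sigma}.
\]
Eventually $\av{g_j^2}\le1$ for all $k$.

\step{Kinetic energy.} We claim that
\begin{equation}\label{eq:kin}
\mathcal D:=\int_k\sum_j\lambda_j\|b_{kj}\psi\|^2\le\fh+o(1).
\end{equation}
The argument is a variant of the factorization in \cite{CHN}. For $p\notin\mathcal B_F$ and $h\in\mathcal B_F$, let
\[
F_{ph}=N^{-1/2}\sum_j\frac{\lambda_jg_j(p,h)}{e_p+e_h}\,b_{p-h,j},\qquad d_{p\sigma}=\sum_h\hat c^*_{h\sigma}F_{ph},\qquad d_{h\sigma}=-\sum_p\hat c^*_{p\sigma}F_{ph}.
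\]
Summing over all momenta, we have $\mathcal D=\int_pe_p\langle\hat c_p\psi,d_p\psi\rangle\le\frac12\fh+\frac12\int_pe_p\|d_p\psi\|^2$. Since $F$ commutes with $\hat c$,
\[
d^*_{p\sigma}d_{p\sigma}=\sum_hF^*_{ph}F_{ph}-\Big|\sum_hF_{ph}^*\hat c_{h\sigma}\Big|^2+\sum_{h,h'}\hat c^*_{h'\sigma}[F_{ph'},F^*_{ph}]\hat c_{h\sigma},
\]
and similarly for $d_{h\sigma}$. The first terms of the two identities contribute $qL^{-3}\sum_{p,h}(e_p+e_h)\|F_{ph}\psi\|^2\le\mathcal D$. The second terms are nonpositive. The commutator has the form $N^{-2}\sum_{r,\sigma'}Y(p,h,h',r)\,\hat a^*_{r+h'-h,\sigma'}\hat a_{r\sigma'}$, with a fixed $Y\in C_c^\infty$. We sum over $p$ and pass to position space. The kernel is then integrable, and the two middle operators are bounded. So the third terms contribute $O(\rho^{-2}q\,n_{\rm ex})=o(1)$. This proves (\ref{eq:kin}).

\step{Oscillators.} For $k\ne0$, let $b_j=(b_{kj}+b_{-kj})/\sqrt2$ and $\phi=\sqrt{2/N}\,\dG(\cos k\cdot x)$. The $b_j$ commute, $\langle\phi^2\rangle=S(k)$, and uniformly in $k$,
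\[
\langle[b_i,b_j^*]\rangle=\delta_{ij}\av{g_j^2}+O(n_{\rm ex}/\rho),\qquad\langle[b_j,\phi]\rangle=\av{g_j}+O(n_{\rm ex}/\rho).
\]
We normalize the $b_j$ with $\nu_j(k)>\delta$, and apply Lemma \ref{lem:osc} b) to them. With (\ref{eq:kin}), this gives
\[
\fh+\frac t2\int_kwS\ge\int_k\frac1{2\pi}\int_0^\infty\ln\Big(1+tw\sum_{j:\,\nu_j(k)>\delta}\frac{2\lambda_j\av{g_j}^2}{\lambda_j^2+\omega^2}\Big)d\omega-o(1).
\]
Pass to the limit along the sequence, and let $\delta\to0$. Then let $G_j$ increase to the indicator of $\{|h|<k_0<|p|<3\Lambda,\ j\eta<\lambda<(j+1)\eta\}$, with $\lambda_j=j\eta$, $j\geq1$. Finally let $\eta\to0$. The sum converges to $\Pi_k(\omega)$ for almost every $k$ in the support of $w$. Fatou's lemma and $\int_0^\infty\Pi_k\,d\omega=\pi S_0(k)$ give (\ref{eq:IR}).

\medskip
\noindent{\bf Case 3: $k_0=0$.} Here $t=1$, and we do not know that the fraction of holes is small. However, $\fh\lesssim1$ shows that the probability measure $n(p)dp/((2\pi)^3\rho)$ converges to $\delta_0$. Hence, for Schwartz functions $g,g'$,
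\begin{equation}\label{eq:flat}
\rho^{-1}\big\langle\dG(|g\rangle\langle g'|)\big\rangle\to\textstyle\int g\,\int\overline{g'},\qquad\big\|\dG(|g\rangle\langle g'|)\psi\big\|\lesssim\rho ,
\end{equation}
where the second bound follows from (\ref{eq:rhon}). Fix a small $\eta>0$, and a real, even Schwartz function $\vartheta$ with $\|\vartheta\|_2=1$ and Fourier support in $|p|\le\eta$. For $\sqrt\eta\le|k|\le2\Lambda$, let $u=\sqrt2\,\vartheta\cos(k\cdot x)$ and $v=\vartheta^2$. Then $\|u\|_2=1$, $u\perp v$ and $\int u=0$. Define
\[
b=\rho^{-1/2}\dG(|v\rangle\langle u|),\qquad\phi=\rho^{-1/2}\dG(u),\qquad\nu=\rho^{-1}\dG(|v\rangle\langle v|).
\]
By (\ref{eq:flat}), the expectations of $\nu$, $[b,b^*]$ and $[b,\phi]$ tend to $1$, uniformly in $k$. Since $|v\rangle\langle v|\le v$,
\[
\langle\nu^2\rangle\le\rho^{-2}\langle\dG(v)^2\rangle+o(1)=1+\rho^{-1}\int_p|\hat v|^2S+o(1)\to1 .
\]
Thus $\|(\nu-1)\psi\|\to0$.

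\step{Cutting off large densities.} Let $\Theta=(1+i(\nu-1)/\eta)^{-1}$. Then $\|\Theta\psi-\psi\|\to0$, $\|\Theta\|\le1$ and $\Theta\nu\Theta^*\le1+\eta$. Let $O$ be multiplication by $u$, or an operator $|g\rangle\langle g'|$. We claim that $\|[\dG(O),\Theta]\psi\|\lesssim1$. To see this, write $\Theta=\int_0^\infty e^{-s}e^{-is(\nu-1)/\eta}ds$. Conjugation with $e^{is\nu/\eta}$ changes $O$ by three fixed operators of rank one, with coefficients $O(s/\rho)$. The claim then follows from (\ref{eq:flat}).

Consequently, the expectations of $[b,b^*]$ and $[b,\phi]$ in $\Theta\psi$ still tend to $1$, and
\[
\|\phi\,\Theta\psi\|\le\|\phi\psi\|+o(1),\qquad\|b\,\Theta\psi\|\le\|\Theta b\psi\|+o(1)\le\sqrt{1+\eta}\,\|a(u)\psi\|+o(1).
\]

\step{Oscillators.} Let $\eps_\eta(k)$ and $w_\eta(k)$ be the infima of $\eps-\eta^2$ and $w$ over $|p-k|\le\eta$. Lemma \ref{lem:osc} b), for one oscillator and the vector $\Theta\psi$, gives
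\[
(1+\eta)^2\int_p|\hat u(p)|^2\Big(\eps_\eta(k)n(p)+\frac{w_\eta(k)}2S(p)\Big)\ge\frac12\Big(\sqrt{\eps_\eta^2+2w_\eta\eps_\eta}-\eps_\eta\Big)-o(1).
\]
We integrate with $dk/(2\pi)^3$, using $2|\hat u(p)|^2=|\hat\vartheta(p-k)|^2+|\hat\vartheta(p+k)|^2$. Once $k_F\le\eta$, the left side becomes at most $(1+\eta)^2(\fh+\frac12\int_kwS)$. As $\eta\to0$, the right side becomes $\int_k(E_k^\eps(w)+w/2)$, evaluated at $k_F=0$. This proves (\ref{eq:IR}).
\end{proof}

\noindent{\bf Conclusion: proof of the lower bound.} Along subsequences with $\cF/t^2\to\infty$, Proposition \ref{prp:UV} already gives the result. Otherwise, the two propositions give
\[
e\ge\frac35k_F^2\rho+4\pi a\theta\rho^2+\theta\int_k\Big(E^\eps_k(tw)+\frac{t^2w}{4k^2}\Big)-C_M\Lambda^{-1/8}t^2-o(t^2).
\]
For $|k|\le M/4$, the integrand is that of $\cR$. By (\ref{eq:tail}) and Lemma \ref{lem:ring}, the integral is thus at least $\cR-Ct^2(M^{-1}+\Lambda^{-1/8})$. We divide by $t^2$ and pass to the limit along the sequence. We then let $\Lambda\to\infty$, and finally $M\to\infty$.

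\section{Upper bound on the ground state energy}\label{sec:up}

We return to the notation of Sections \ref{sec:T} and \ref{sec:prop}, and compute the energy of $\psi=\psi_1$ for the potential $W$.

\step{Kinetic energy.} The derivative of the kinetic energy in $s$ is $2\Re\langle[\dG(-\Delta),B^*]\rangle$. The commutator has the same form as $B^*$, with the kernel multiplied by $2k^2+2k\cdot(h-h')$. As for (\ref{eq:kappa}), and since $2k^2\hat\varphi$ is the Fourier transform of $W(1-\varphi)$, the new position space kernel has total mass $O(t)$. By Proposition \ref{prp:bos}, the derivative per unit volume is $\theta$ times its bosonic value, up to $o(t^2)$. Integrating,
\begin{equation}\label{eq:T}
L^{-3}\langle\dG(-\Delta)\rangle=\frac35k_F^2\rho+\theta\int_k\tr\lambda\sinh^2K_k+o(t^2).
\end{equation}

\step{Interaction energy.} Let $|x-y|\le\ell$. The number of particles outside $\mathcal B_F$ is even in $\psi$. Therefore
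\begin{align*}
\|a_ya_x\psi\|^2={}&\rho^2\|f_yf_x\psi\|^2+\rho\|f_yc_x\psi\|^2+\rho\|c_yf_x\psi\|^2+\|c_yc_x\psi\|^2\\
&+2\rho\Re(\alpha_1+\gamma_1)+O(\rho t^2/q).
\end{align*}
Here $\alpha_1,\gamma_1$ are taken for $b(x,x)$ and $b(y,y)$ with $f^\sharp=f$, and the error comes from one anticommutator. The second and third terms are at most $\rho\|c_x\psi\|^2$ each. Moving the operators $f^*$ to the right, we find
\[
\rho^2\|f_yf_x\psi\|^2=\rho^2\big(\theta+O(\ell^2)\big)-2\rho\|c_x\psi\|^2+O(\rho t^2/q)+\rho^2\|f_x^*f_y^*\psi\|^2 .
\]
By Proposition \ref{prp:mom} and (\ref{eq:kappa}), the last term is $o(a\rho^2)$, and $\|c_yc_x\psi\|^2\le\theta\rho^2\varphi(x-y)^2+O(t^2/\ell)$. Since $\ell^2\ll a\ll\ell$, Proposition \ref{prp:bos} gives
\[
\|a_ya_x\psi\|^2\le\theta\rho^2\big(1+\varphi(x-y)^2\big)+2\theta\rho\Re(\alpha_1^{\rm B}+\gamma_1^{\rm B})+o(t^2/a).
\]
We integrate against $W/2$, add (\ref{eq:T}), and use (\ref{eq:a}) for $W$. With $\mathcal G_k$ as in (\ref{eq:G}), the result is
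\begin{equation}\label{eq:up}
\frac{\langle\cH_W\rangle}{L^3}\le\frac35k_F^2\rho+4\pi a\theta\rho^2+\theta\int_k\Big[\mathcal G_k(K_k,\rho\hat W)+\rho^2(\hat W\hat\varphi-k^2\hat\varphi^2)\Big]+o(t^2).
\end{equation}

\step{Momenta $|k|\ge2\Lambda$.} Here $K_k=-y|v\rangle\langle v|$, with $y=\rho\hat\varphi(k)$ and $|y|\le t/2k^2$. Thus
\[
\mathcal G_k=k^2\sinh^2\big(y\av{v^2}\big)+\frac{\rho\hat W}2\,\frac{\av v^2}{\av{v^2}}\big(e^{-2y\av{v^2}}-1\big).
\]
Since $1-C\beta\le\av{v^2}\le\av v\le1$, the bracket in (\ref{eq:up}) is at most $Ct^2|k|^{-4}+C\beta\rho^2|\hat W\hat\varphi|$. The Coulomb energies of $W$ and $W(1-\varphi)$ are at most $Ca^2/\ell$, so $\int_k|\hat W\hat\varphi|\le Ca^2/\ell$. As $\beta\ll\ell$, this region contributes at most $Ct^2/\Lambda+o(t^2)$.

\step{Momenta $|k|<2\Lambda$.} Here $\rho\hat W/t\to1$ and $2k^2\rho\hat\varphi/t\to1$, so the second term in the bracket is $(1+o(1))t^2/4k^2$. In the variables $\xi,\xi'$, the kernel $K_k/t$ converges to $\tilde A_k=A_k-m/2k^2$ in Hilbert--Schmidt norm, uniformly in $k$. Hence $t^{-2}\mathcal G_k$ converges to
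\[
t_0^{-2}\,\mathcal G_k(t_0\tilde A_k,t_0)\quad\text{if }t_0>0,\qquad\tr\lambda\tilde A_k^2+\langle1,\tilde A_k1\rangle\quad\text{if }t_0=0,
\]
where now $\lambda=k^2+2k_0k\cdot\xi$. These functionals are Lipschitz on bounded sets of Hilbert--Schmidt operators. By truncation and mollification of $A$, we may therefore use any bounded measurable $\tilde A$ on the set (\ref{eq:O}) with the required symmetries.

Fix $\eta>0$. If $t_0=0$, we take $\tilde A_k=-\one(\lambda,\lambda'>\eta)/(\lambda+\lambda')$. The value of the functional is $-\frac12\av{\one(\lambda,\lambda'>\eta)/(\lambda+\lambda')}$.

If $t_0>0$, consider the nonempty cells $\{\xi:j\eta<\lambda\le(j+1)\eta\}$, $j\ge1$. Let $u_j^2$ be their measures, and $\lambda_j$ the means of $\lambda$ over them. We take for $t_0\tilde A_k$ the matrix of Lemma \ref{lem:osc} a), in the basis of normalized indicators of the cells. Then $\mathcal G_k$ equals $E_k(t_0)$, with $\Pi_k$ replaced by $\sum_j2\lambda_ju_j^2/(\lambda_j^2+\omega^2)$.

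We let $\eta\to0$, using (\ref{eq:second}) in the first case and Fatou's lemma in the second. It follows that, for a suitable $A$,
\[
\int_{|k|<2\Lambda}\mathcal G_k(K_k,\rho\hat W)\le\int_{|k|<2\Lambda}E_k(t)+\Lambda^{-1}t^2+o(t^2).
\]

\noindent{\bf Conclusion: proof of the upper bound.} With Lemma \ref{lem:ring}, we have shown that
\[
L^{-3}\langle\cH_W\rangle\le\frac35k_F^2\rho+\theta(4\pi a\rho^2+\cR)+C\Lambda^{-1}t^2+o(t^2).
\]
In particular, the interaction energy density is $O(a\rho^2)$. Since $W(0)\ge ca/\ell^3$, we get $L^{-3}\langle\mathcal C\rangle\lesssim\rho^2\ell^3=o(t^2)$.

Let $\mu\ge0$ be a slope of $e(\cdot,q)$ at $\rho$. By (\ref{eq:ens}) and Corollary \ref{cor:mu}, $\mu\le C$. By Lemma \ref{lem:soft},
\[
e-\mu\rho\le L^{-3}\langle\cH_W\rangle-\mu\rho+o(t^2).
\]
Since $\Lambda$ is arbitrary, the upper bound follows, and Theorem \ref{thm:main} is proved.\qed

\appendix
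\section{Properties of the ring sum}

For $k_F=0$ we define $E_k$ by (\ref{eq:Ek}), with $\av\cdot$ the evaluation at $h=0$. We shall use
\begin{equation}\label{eq:log}
\int_0^\infty\ln\frac{x^2+\omega^2}{y^2+\omega^2}\,d\omega=\pi(x-y),\qquad x,y\ge0 .
\end{equation}

\begin{lemma}\label{lem:ring}
Let $\max\{t,k_F\}=1$. For $|k|\ge4$, we have $|E_k(t)+t^2/4k^2|\le Ct^2|k|^{-4}$. As $t\downarrow0$,
\begin{equation}\label{eq:second}
t^{-2}E_k(t)\downarrow-\tfrac12\av{(\lambda+\lambda')^{-1}}\ge-\tfrac14\av{\lambda^{-1}} .
\end{equation}
The integral of $t^{-2}E_k$ over a bounded set extends continuously to all such $(t,k_F)$. The last two statements also hold for $E_k^\eps$, and continuity holds with $tw(k)$ as argument. Finally, $c\le\cR/t^2\le C$, the function $\cR(t,1)/t^2$ is strictly increasing, and for $t=8\pi a\rho$,
\[
\lim_{t/k_F^2\to0}\frac{\cR}{a^2\rho^2k_F}=\frac{24}{35}(11-2\ln2),\qquad\cR(t,0)=4\pi a\rho^2\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}.
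\]
\end{lemma}
\begin{proof}
The function $(\ln(1+x)-x)/x^2$ increases strictly from $-1/2$, and $\int_0^\infty\Pi_k^2\,d\omega=2\pi\av{(\lambda+\lambda')^{-1}}$. This gives (\ref{eq:second}) and the monotonicity. The function $\av{\lambda^{-1}}$ is locally integrable in $k$, as one sees in the variables $h+k$ and $h$. For $|k|\ge4$, the terms beyond second order are at most $Ct^3|k|^{-4}$. The tail bound follows by expanding $\lambda=k^2+2k\cdot h$, since the linear term averages to zero.

Continuity follows by dominated convergence, using $\Pi_k\lesssim\min\{\omega^{-1},\omega^{-2}\}$, $-t/2\le E_k\le0$ and (\ref{eq:second}). The limit $t\to0$ is the Huang--Yang integral, which is evaluated in \cite{GHNS}. For $k_F=0$, (\ref{eq:log}) gives $E_k=\frac12(\sqrt{k^4+2tk^2}-k^2-t)$, and $\cR$ is the Lee--Huang--Yang integral. Both values are positive, so $c\le\cR/t^2\le C$ by monotonicity and compactness.
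\end{proof}

\begin{lemma}[Oscillators]\label{lem:osc}
Let $\lambda=\operatorname{diag}(\lambda_j)>0$, $u\in\mathbb R^n$, $t\ge0$, and
\[
\mathsf E=\frac1{2\pi}\int_0^\infty\ln\Big(1+t\sum_j\frac{2\lambda_ju_j^2}{\lambda_j^2+\omega^2}\Big)d\omega .
\]
\begin{itemize}
\item[a)] There is a real symmetric matrix $K$, depending continuously on the data, with $\tr\lambda\sinh^2K+\frac t2\langle u,e^{2K}u\rangle=\mathsf E$ and $|K_{ij}|\lesssim|u_iu_j|$.
\item[b)] Let $b_j$ be commuting operators and $\phi=\phi^*$. If, in some vector, $\langle[b_i,b_j^*]\rangle=\delta_{ij}+o(1)$ and $\langle[b_j,\phi]\rangle=u_j+o(1)$, then $\sum_j\lambda_j\langle b_j^*b_j\rangle+\frac t2\langle\phi^2\rangle\ge\mathsf E-o(1)$.
\end{itemize}
The estimates are uniform if $n$, $\lambda$, $\lambda^{-1}$, $u$ and $t$ are bounded.
\end{lemma}
\begin{proof}
Let $T=\lambda+2t\,uu^{\mathsf T}$ and $O=(\lambda^{1/2}T\lambda^{1/2})^{1/2}$. The argument of the logarithm is $\det(O^2+\omega^2)/\det(\lambda^2+\omega^2)$. By (\ref{eq:log}), $\mathsf E=\frac12\tr(O-\lambda)$.

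The expression in a) is $\frac14\tr(Te^{2K}+\lambda e^{-2K})-\frac12\tr\lambda$. It equals $\mathsf E$ for $e^{2K}=\lambda^{1/2}O^{-1}\lambda^{1/2}$. The entry $K_{ij}$ is smooth in $u$ and vanishes if $u_iu_j=0$, and $K_{ii}$ is even in $u_i$. This gives the bound.

For b), write $b=(Q+iP)/\sqrt2$ with symmetric $Q,P$. The operator $D=\phi-\sqrt2\,u\cdot Q$ satisfies $\langle[D,P_j]\rangle=o(1)$. So $Q'=Q+\sqrt2\,t\,T^{-1}u\,D$ satisfies $\langle[Q'_i,P_j]\rangle=i\delta_{ij}+o(1)$. Since $2t\langle u,T^{-1}u\rangle\le1$, completing the square gives $Q\cdot\lambda Q+t\phi^2\ge Q'\cdot TQ'$. We apply the uncertainty principle to the components of $\lambda^{-1/2}Q'$ and $\lambda^{1/2}P$ in an eigenbasis of $O$. This yields $\langle Q'\cdot TQ'+P\cdot\lambda P\rangle\ge\tr O-o(1)$, which proves b).
\end{proof}

\section{Estimates on the cutoff functions}

\begin{lemma}\label{lem:cut}
In the notation of Section \ref{sec:low}, $\|G\|_1\le C$. For $|h|,|h'|\le4M$, the function $I-I(0,0)$ and its derivatives up to order ten are bounded by $C_Ma^2(\Gamma^{-1}+o(1))$. Moreover,
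\begin{equation}\label{eq:I00}
\Big|\frac12\int g\varphi_V-\frac14I(0,0)-(4\pi a)^2\int_k\frac w{k^2}\Big|\le a^2\big(C\Lambda^{-1/8}+o(1)\big),
\end{equation}
and for $|k|\ge M/4$,
\begin{equation}\label{eq:tail}
E_k^\eps(tw)+\frac{t^2w}{4k^2}\ge-Ct^2\,\frac{1+\Gamma\,\one(|k|\ge\Lambda/4)}{|k|^4}.
\end{equation}
\end{lemma}
\begin{proof}
Since $m,w\ge0$ are smooth on the scale $\Lambda$, we have $|\nabla m|^2\le C\Lambda^{-2}\min\{m,w\}$. Hence $\tau$ is comparable to $\Gamma+mp^2$, with $|\nabla\tau|^2\le C\tau$ and $|\nabla^2\tau|\le C$. It follows that
\[
\|G\|_1\le C\|\tau^{-1}\|_2^{1/4}\|\nabla^2\tau^{-1}\|_2^{3/4}\le C\Lambda^{3/2}\Gamma^{-7/4}\le C .
\]
Also, $\tau(p)$ is comparable to $\tau(p-h)$, so $m(p-h)/\tau(p)\le C|p-h|^{-2}$.

The function $I$ is even, so its gradient vanishes at the origin. It is enough to bound derivatives of order $j\ge2$. If none falls on $m$, we use the Cauchy--Schwarz inequality and the Coulomb energy bound $\int|\partial^\alpha\hat g|^2/p^2\le Ca^{1+2|\alpha|}$. This gives $O(a^3)$. Otherwise the integral is restricted to $\Lambda/2\le|p|\le3\Lambda$, and a derivative on $\hat g$ again gives $O(a^3)$. If all derivatives fall on $m$, we get $Ca^2\Lambda^{3-j}/\Gamma$ for $j\ge3$. For $j=2$, the bounds on $|\nabla m|^2$ and $m/\tau$ give $Ca^2/\Lambda$.

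For (\ref{eq:I00}), we use $2\int g\varphi_V=\int_k\hat g^2/k^2$ and
\[
\frac1{k^2}-\frac{m^2}\tau=\frac w{k^2}+\frac{m(\tau-mk^2)}{k^2\tau}.
\]
The last term is bounded by $C\Gamma|k|^{-4}\one(|k|\ge\Lambda)$.

Finally, $|\eps-wp^2|\le C_1+\Gamma\,\one(|p|\ge\Lambda/4)$. For $|p|\ge M/8$, we have $\eps\ge c(wp^2+M^2)$, $|\nabla\eps|^2\le C\eps$ and $|\nabla^2\eps|\le C$. Taylor expansion in $h$ gives $\av{\lambda^{-1}}\le\eps(k)^{-1}+C\eps(k)^{-2}$. Together with (\ref{eq:second}) and $w/\eps\le C/k^2$, this proves (\ref{eq:tail}).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein. The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound. arXiv:2603.13084. Lee--Huang--Yang energy for dilute Bose gases: an upper bound for general potentials. arXiv:2609.25314.
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta, B. Schlein. Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit. arXiv:2610.25262.
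\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer. Correlation energy of a weakly interacting Fermi gas. \emph{Invent. Math.} 225 (2021), 885.
\bibitem{Br} M. Brooks. Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond. \emph{Commun. Math. Phys.} 406 (2025).
\bibitem{CWZ} X. Chen, J. Wu, Z. Zhang. The second order Huang--Yang approximation to the Fermi thermodynamic pressure. arXiv:2505.23136.
\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau. Ground-state energy of a low-density Bose gas: a second-order upper bound. \emph{Phys. Rev. A} 78 (2008), 053627.
\bibitem{FGHP} M. Falconi, E. L. Giacomelli, C. Hainzl, M. Porta. The dilute Fermi gas via Bogoliubov theory. \emph{Ann. Henri Poincar\'e} 22 (2021), 2283.
\bibitem{FS} S. Fournais, J. P. Solovej. The energy of dilute Bose gases. \emph{Ann. of Math.} 192 (2020), 893. Part II: \emph{Invent. Math.} 232 (2023), 863.
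\bibitem{FH} R. J. Furnstahl, H.-W. Hammer. Effective field theory for Fermi systems in a large $N$ expansion. \emph{Ann. Phys.} 302 (2002), 206. arXiv:nucl-th/0208058.
\bibitem{GHNS} E. L. Giacomelli, C. Hainzl, P. T. Nam, R. Seiringer. The Huang--Yang formula for the low-density Fermi gas: upper bound. arXiv:2409.17914. The Huang--Yang conjecture for the low-density Fermi gas. arXiv:2505.22340.
\bibitem{HSS} C. Hainzl, F. Saxler, R. Seiringer. The Huang--Yang formula for a two-dimensional Fermi gas: upper bound. arXiv:2606.03356.
\bibitem{HO} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof. ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules. \emph{Phys. Rev. A} 16 (1977), 1782.
\bibitem{CHN} M. R. Christiansen, C. Hainzl, P. T. Nam. The correlation energy of the electron gas in the mean-field regime. arXiv:2405.01386.
\bibitem{HY} K. Huang, C. N. Yang. Quantum-mechanical many-body problem with hard-sphere interaction. \emph{Phys. Rev.} 105 (1957), 767.
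\bibitem{JW} A. D. Jackson, T. Wettig. \emph{Phys. Rep.} 237 (1994), 325.
\bibitem{LHY} T. D. Lee, K. Huang, C. N. Yang. Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties. \emph{Phys. Rev.} 106 (1957), 1135.
\bibitem{LeeY} T. D. Lee, C. N. Yang. Many-body problem in quantum mechanics and quantum statistical mechanics. \emph{Phys. Rev.} 105 (1957), 1119.
\bibitem{LSS} E. H. Lieb, R. Seiringer, J. P. Solovej. Ground-state energy of the low-density Fermi gas. \emph{Phys. Rev. A} 71 (2005), 053605.
\bibitem{LY} E. H. Lieb, J. Yngvason. Ground state energy of the low density Bose gas. \emph{Phys. Rev. Lett.} 80 (1998), 2504. See also Theorem 2.4 in E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, \emph{The Mathematics of the Bose Gas and its Condensation}, Birkh\"auser, 2005.
\bibitem{PS} L. Pitaevskii, S. Stringari. Uncertainty principle, quantum fluctuations, and broken symmetries. \emph{J. Low Temp. Phys.} 85 (1991), 377.
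\bibitem{R} D. Ruelle. \emph{Statistical Mechanics: Rigorous Results}. Benjamin, 1969. D. W. Robinson. \emph{The Thermodynamic Pressure in Quantum Statistical Mechanics}. Springer, 1971.
\bibitem{Song} B. Song, Y. Yan, C. He, Z. Ren, Q. Zhou, G.-B. Jo. Evidence for bosonization in a three-dimensional gas of $SU(N)$ fermions. arXiv:1912.12105.
\bibitem{YY} H.-T. Yau, J. Yin. The second order upper bound for the ground energy of a Bose gas. \emph{J. Stat. Phys.} 136 (2009), 453.
\end{thebibliography}

\end{document}
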